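# Robust transitivity of derived-from-Anosov maps of $\mathbb T^3$: a sharp parameter range and a non-transitive example

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Throughout, *partially hyperbolic* refers to a splitting $E^s\oplus E^c\oplus E^u$ of $T\mathbb T^3$ into line bundles, and $W^s,W^u$ are the strong foliations. A *DA map* is a partially hyperbolic diffeomorphism homotopic to an automorphism $A$ with eigenvalues $0<\lambda_s<1<\lambda_c<\lambda_u$.

A property holds *robustly* if it holds for all $C^1$ diffeomorphisms in a $C^1$ neighbourhood. The *index* of a hyperbolic set is its unstable dimension. A *robust heterodimensional cycle* is a pair of transitive hyperbolic sets of different indices such that, robustly, the unstable set of each meets the stable set of the other.

Consider the family
$$f_{k,b}(x,y,z)=(kx-y-z,\;x+y-b\sin 2\pi x,\;x).$$

### Previous results

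Cantarino, Hammerlindl and Tucker [CHT] gave a computer-assisted proof of the following. For $k=16$ and $b\in[0.9995,1.0005]$, the map $f_{k,b}$ is partially hyperbolic and robustly transitive, and robustly has minimal strong foliations and heterodimensional cycles.

The closest general results are these.

- Pujals and Sambarino [PS] showed that a minimal $W^s$ is robustly minimal under their property SH, recalled in §2.
- Rodriguez Hertz, Ures and Yang [RUY] proved robust minimality of $W^s$ for $C^2$ DA maps whose center-unstable Jacobian exceeds $\lambda_u$ almost everywhere on each unstable leaf. Yang [Y] gave a criterion for robust transitivity of conservative maps that requires a nonzero center exponent.
- Crovisier and Potrie [CP, Theorem C] showed that, in an open and dense set of conservative partially hyperbolic maps, each map is Anosov or has both strong foliations robustly minimal. This does not decide the question for a given map.
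- Avila, Crovisier and Wilkinson [ACW] showed that, under SH and a transversality condition, minimality of both foliations persists under $C^1$-small perturbations *of class $C^{1+}$*. With Eskin, Potrie and Zhang they have announced minimality of both foliations for smooth DA maps that are Anosov or conservative (see [ACW, CHT]).

### New results

Put
$$b_*(k)=\frac1{2\pi}\max_{0<\lambda<1}\Big(k+2-(k+1)\lambda+\lambda^2-\frac1\lambda\Big)>\frac{(\sqrt{k+1}-1)^2}{2\pi}.$$

**Theorem 1.** *Let $k\ge5$ be an integer and let $b\ge0$.*

1. *$f_{k,b}$ is partially hyperbolic if and only if $b<b_*(k)$.*
2. *If $b<b_*(k)$, then $W^s$ is robustly minimal. Hence $f_{k,b}$ is robustly transitive, and even robustly topologically mixing. Moreover, $W^u$ is minimal for $f_{k,b}$ and for every $C^2$ diffeomorphism $C^1$-close to it.*
3. *If $\frac1{2\pi}<b<b_*(k)$, then both strong foliations are robustly minimal and $f_{k,b}$ has a robust heterodimensional cycle. For $b\le\frac1{2\pi}$ it has no robust heterodimensional cycle.*

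So, for $k\ge5$ and $b\geq 0$, the conclusion of the main theorem of [CHT] holds **exactly** when $\frac1{2\pi}<b<b_*(k)$. For $k=16$ this is the interval $(0.159\ldots,\,1.561\ldots)$. The proof uses no computer.

The main step is a general result. Under the Pujals–Sambarino hypotheses for one foliation, a single periodic point of index 1 makes the other foliation robustly minimal too.

**Theorem 2.** *Let $f$ be a $C^2$ DA map with property SH and with $W^s$ minimal. Then $W^u$ is minimal. If $f$ also has a hyperbolic periodic point of index 1, then $f^{-1}$ has property SH, both strong foliations are robustly minimal, and $f$ has a robust heterodimensional cycle.*

In Theorem 1, transitivity holds throughout the partially hyperbolic range. We show that this is not a general property of DA maps.

**Theorem 3.** *There is a $C^\infty$ DA map $f$ and a compact set $\varnothing\ne N_1\subsetneq\mathbb T^3$ with $f(N_1)\subset\operatorname{int}N_1$. In particular, $f$ is robustly not chain transitive.*

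This disproves the conjecture of Ures that all DA maps are transitive ([U, Question 6.6]; see [RUY, §1.1]). It contradicts the assertion of the preprint [G] that all DA maps are chain transitive. The same assertion is quoted in [CP] to deduce Corollary D there, so that corollary fails in the homotopy class of our example. Theorems A–C of [CP] allow trapping regions and are unaffected. The proof of Theorem 3, in §5, is elementary and independent of the other sections.

## 2. Background

We use the same notation on $\mathbb T^3$ and on $\mathbb R^3$.

### The semiconjugacy

For a DA map $f$ there is a continuous $H:\mathbb R^3\to\mathbb R^3$ such that $Hf=AH$ and $H-\mathrm{id}$ is periodic. Write $H=(H^s,H^c,H^u)$ in an eigenbasis of $A$. Each eigenline of $A$ is dense in $\mathbb T^3$. We use the following standard facts ([Po, U]; see [RUY, §2.1]).

**(F1)** The map $f$ has invariant center-stable, center-unstable and center foliations. Their leaves in $\mathbb R^3$ are the level sets of $H^u$, of $H^s$, and of $(H^s,H^u)$, respectively. The function $H^u$ maps each unstable leaf homeomorphically onto $\mathbb R$. The map $H$ sends each stable leaf homeomorphically onto a stable line of $A$. The fibres of $H$ are points or compact center arcs.

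Orient the center leaves so that $H^c$ is nondecreasing. Let $x_r$ be the point of $W^u(x)$ with $H^u(x_r)=H^u(x)+r$. This defines a continuous flow commuting with $\mathbb Z^3$, and $f(x_r)=(fx)_{\lambda_ur}$. The flow permutes the center-stable leaves. It also permutes the center leaves, preserving their orientation.

For $y\in W^{cs}(x)$, let $\Pi_x(y)$ be the unique point of $W^s(y)\cap W^c(x)$. It depends continuously on $(x,y)$, and $H^c(\Pi_x y)=H^c(y)$.

**Lemma 2.1.** *$W^s$ is minimal if and only if the set $\mathcal R$ of points whose $H$-fibre is a single point is dense.*

*Proof.* Each center leaf contains only countably many nontrivial fibres, so $\mathcal R\neq\varnothing$. Stable holonomy between center leaves preserves $H^c$, so $\mathcal R$ is a union of stable leaves. This gives one implication. Conversely, the closure of a stable leaf in $\mathbb T^3$ is mapped onto $\mathbb T^3$ by $H$, so it contains $\mathcal R$. ∎

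### Distortion and property SH

Write $J_n(x)=\|Df^n|E^c_x\|$ for $n\in\mathbb Z$.

**(F2)** [PSW, Br] If $f$ is $C^2$, then $\log J_1$ is $\theta$-Hölder for some $\theta\in(0,1]$. For bounded $r$, the holonomies $x\mapsto x_r$ are uniformly locally $\alpha$-Hölder between center-stable leaves, for some $\alpha>0$. They are uniformly $C^1$ between center leaves.

Summing a geometric series gives
$$|\log J_n(z)-\log J_n(w)|\le C\,d_s(z,w)^\theta\qquad(z\in W^s(w),\ n\ge0).\tag{2.1}$$
The same holds for $J_{-n}$ along unstable leaves.

We say that $f$ has *property SH* if there are $R,C,\chi>0$ such that every unstable arc of length $R$ meets
$$X_f=\{x:\ J_n(f^mx)\ge C^{-1}e^{\chi n}\text{ for all }m,n\ge0\}.$$

**(F3)** [PS] If a partially hyperbolic diffeomorphism has SH and $W^s$ is minimal, then $W^s$ is robustly minimal.

We also use the standard fact that minimality of a strong foliation implies topological mixing.

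**Lemma 2.2.** *Let $f$ be $C^2$ and partially hyperbolic. Suppose there is $R$ such that $\sup\{J_n(y):y\in\gamma,\ n\ge0\}=\infty$ for every unstable arc $\gamma$ of length $R$. Then SH holds, with uniform constants, in a $C^1$ neighbourhood of $f$.*

*Proof.* Let $\gamma$ be an unstable arc of length $3R$. Choose $y$ in its middle third and $n$ with $J_n(y)$ very large. Then $n$ is large, so the $f^n$-preimage of the unstable arc of length $4R$ centred at $f^ny$ lies in the interior of $\gamma$. By bounded distortion, $J_n>2$ on this preimage.

These conditions are open in the arc and in the map. By compactness, there is $N$ with the following property for all $g$ near $f$. Every unstable arc of $g$ of length $3R$ has a subarc that some $g^n$, $1\le n\le N$, maps onto an arc of length $3R$, with center derivative greater than $2$ throughout. Iterate this and intersect the nested subarcs. ∎

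## 3. The family $f_{k,b}$

Fix $k\ge5$, and put $f=f_{k,b}$ and $\beta=2\pi b$. Along an orbit in $\mathbb R^3$ we have $z_n=x_{n-1}$ and $y_n=kx_n-x_{n+1}-x_{n-1}$. Thus $(x_{-1},x_0,x_1)$ are linear coordinates, and
$$x_{n+2}-(k+1)x_{n+1}+(k+2)x_n-x_{n-1}=b\sin2\pi x_n .$$
For two orbits put $m_n=(x_n+x_n')/2$ and $d_n=|x_n'-x_n|$. Their difference $\xi_n=x'_n-x_n$ satisfies
$$\xi_{n+2}-(k+1)\xi_{n+1}+(k+1+a_n)\xi_n-\xi_{n-1}=0,\tag{3.1}$$
where
$$a_n=1-\beta\cos(2\pi m_n)\,\frac{\sin\pi d_n}{\pi d_n}\in[1-\beta,1+\beta].\tag{3.2}$$
The quotient is read as $1$ when $d_n=0$. When the two orbits coincide, (3.1) is the equation for tangent vectors.

### 3.1 The partially hyperbolic range

For constant $a_n=a$, the characteristic polynomial of (3.1) is
$$P_a(\lambda)=\lambda\,(a-q(\lambda)),\qquad q(\lambda)=(\lambda-1)(k-\lambda-1/\lambda).$$
On $(0,\infty)$, the derivative $q'=k+1-2\lambda-\lambda^{-2}$ is concave, and it is positive at $1$. So $q$ decreases from $+\infty$ to a local minimum at some $\sigma<1$, then increases, then decreases to $-\infty$. By definition, $2\pi b_*=1-q(\sigma)$.

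Put $\rho=k-2$ and $B=k-\frac83$. We claim that
$$2\pi b_*\le B\le q(\rho)-1.\tag{3.3}$$
The second inequality follows from $q(\rho)=2k-7+\frac1{k-2}$. For the first, on $(0,1)$ we have
$$-q(\lambda)\le(k-5)+6-(6\lambda+\lambda^{-1}-\lambda^2).$$
On $(0,\frac12]$, the last bracket is at least $\frac{11}2\lambda+\lambda^{-1}\ge\sqrt{22}>\frac{14}3$. It is increasing on $[\frac12,1]$. This proves (3.3).

If $a\in(q(\sigma),q(\rho))$, then $P_a$ has roots $0<\mu_1<\sigma<\mu_2<\rho<\mu_3$, and $\mu_2-1$ has the sign of $a$. Taking $a=1$ shows that the linear part of $f$ has eigenvalues as in our definition of DA maps.

**Lemma 3.1.** *Let $[a_-,a_+]\subset(q(\sigma),q(\rho))$, and let $r>0$ satisfy $q(r)\notin[a_-,a_+]$. Then $r^{-1}$ times the linear cocycle defined by (3.1) over the shift on $[a_-,a_+]^{\mathbb Z}$ is uniformly hyperbolic. Its stable dimension is the number of roots of $P_a$ in $(0,r)$, for any $a\in[a_-,a_+]$.*

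*Proof.* Let $\bar a$ be the midpoint of $[a_-,a_+]$, and let $\mu_i$ be the roots of $P_{\bar a}$. The shift $S$ multiplies the norm $\|\xi\|=\sup_nr^{-n}|\xi_n|$ by $r$. Since the $\mu_i$ are positive, every sequence of finite norm satisfies
$$\|S^{-1}P_{\bar a}(S)\xi\|\ge r^{-1}\prod_i|r-\mu_i|\,\|\xi\|=|\bar a-q(r)|\,\|\xi\|.$$
If $\xi$ solves (3.1), the left side is at most $\frac12(a_+-a_-)\|\xi\|$. Hence $\xi=0$.

A linear cocycle with no nonzero bounded orbit over a chain transitive compact base is uniformly hyperbolic [Se]. Our base is connected, so the stable dimension can be read off at a constant sequence. ∎

*Proof of Theorem 1(1).* If $b<b_*$, then $[1-\beta,1+\beta]\subset(q(\sigma),q(\rho))$ by (3.3). Lemma 3.1 with $r=\sigma$ and $r=\rho$ shows that $f$ is partially hyperbolic.

Conversely, suppose $f$ is partially hyperbolic. By (F1), it preserves the orientations of $W^s(0)$ and $W^u(0)$. Since $\det Df=1$, the matrix $Df(0)$ has three distinct positive eigenvalues. So $q(\lambda)=1-\beta$ has three distinct positive solutions. This forces $1-\beta>q(\sigma)$, that is, $b<b_*$. ∎

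For the rest of this section assume $b<b_*$, and put $\varepsilon=1-\beta/B>0$.

**Lemma 3.2.** *Suppose that the sequence (3.2) satisfies $a_n\ge\varepsilon$ for all $n\ge n_0$. Then (3.1) has no nonzero solution bounded on $\mathbb Z$. If the sequence comes from the single orbit of a point $w$, then $f^{n_0}w\in X_f$, for constants $C,\chi$ independent of $w$.*

*Proof.* Replace $a_n$ by $1$ for $n<n_0$. This does not affect the evolution from time $n_0$ on. Apply Lemma 3.1 to $[\varepsilon,1+\beta]$, with $r=\sigma$ and with $r=1$. The two stable spaces are nested and one-dimensional, so they are equal.

Hence, from time $n_0$ on, the cocycle expands uniformly modulo this line. For a single orbit the line is $E^s$, which gives the second claim.

Also, every solution bounded in forward time is $O(\sigma^n)$ as $n\to+\infty$. If a solution of the original equation is bounded on $\mathbb Z$, then $\sigma^{-n}\xi_n$ is therefore bounded on $\mathbb Z$. By Lemma 3.1 it vanishes. ∎

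### 3.2 Selecting pairs of orbits

Put $\zeta_n=\xi_{n+1}-\rho\xi_n$. Equation (3.1) becomes
$$\zeta_{n+1}=3\zeta_n-\rho^{-1}\zeta_{n-1}+(q(\rho)-a_n)\,\xi_n .$$
So the cone $\{\xi_{-1}\ge0,\ \zeta_0\ge\zeta_{-1}\ge0\}$ is forward invariant. It is closed and has nonempty interior, so at each point it contains a half-line of $E^u$.

A nonzero vector in this half-line satisfies $\xi_{n+1}\ge\rho\xi_n\ge0$ for all $n\in\mathbb Z$. No $\xi_n$ vanishes, since otherwise all earlier terms would vanish. Choosing the sign of $H^u$ suitably, we obtain:

$$\text{along the flow, each }x_n\text{ is strictly increasing and }dx_{n+1}\ge\rho\,dx_n.\tag{3.4}$$

Fix $w,w'\in\mathbb R^3$, possibly equal. Write $m_n(r),d_n(r),a_n(r)$ for the quantities associated with the pair $w_r,w'_r$. Put $\eta=1/(2k-8)\le\frac12$.

**Lemma 3.3.** *If $m_n$ increases by at least $\eta$ on a compact interval, then that interval contains an $r$ with $a_j(r)\ge\varepsilon$ for all $j>n$.*

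*Proof.* Write $m=m_{n+1}$ and $d=d_{n+1}$. By nesting, it suffices to find a closed subinterval on which $a_{n+1}\ge\varepsilon$ and $m$ increases by $\eta$. By (3.4), $m$ increases by at least $\rho\eta=\frac12+2\eta$ on the given interval, and increments satisfy $|\Delta d|\le2|\Delta m|$.

Call $r$ *bad* if $a_{n+1}(r)<\varepsilon$. At a bad parameter,
$$\cos(2\pi m)\frac{\sin\pi d}{\pi d}>\frac1B.$$
This has two consequences. First, $(m,d)$ lies in one of the boxes
$$\{|m-i-j/2|<\tfrac14,\ \ j\le d<j+1\},\qquad i\in\mathbb Z,\ j\in\mathbb Z_{\ge0}.$$
Second, $d$ avoids the intervals $[\,j-\frac1{B+1},\,j+\frac1{B-1}]$ for integers $j\ge1$, because on them
$$\frac{|\sin\pi d|}{\pi d}\le\frac{|d-j|}d\le\frac1B.$$
These intervals have length $2/(B-1/B)\ge2\eta$. Indeed, $B-1/B=40/21<2$ when $k=5$, and $B\le2k-8$ when $k\ge6$.

So the $m$-values of two bad parameters differ by less than $\frac12$ if they belong to the same box, and by at least $\eta$ otherwise.

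If the initial subinterval of $m$-length $\eta$ has no bad parameter, we are done. Otherwise pick a bad parameter in it, and let $m^*$ be the supremum of $m$ over the bad parameters belonging to the same box. Then $[m^*,m^*+\eta]$ lies in the range of $m$, and its interior contains no bad value. Since being bad is an open condition, its endpoints are not bad either. ∎

**Proposition 3.4.** *If $0\le b<b_*(k)$, then $f$ has SH and $W^s$ is minimal.*

*Proof.* Property SH follows from Lemmas 3.2 and 3.3 with $w=w'$.

Suppose that $W^s$ is not minimal. By Lemma 2.1 there are a nontrivial center arc $I=[w,w']$ and an open interval of parameters $r$ such that $I_r\cap\mathcal R=\varnothing$. For these $r$, the set $H^c(I_r)$ is countable and connected, so $H(w_r)=H(w'_r)$. Hence the full orbits of $w_r$ and $w_r'$ stay at bounded distance.

For large $n$, the function $m_n$ increases by more than $\eta$ on this parameter interval. Lemma 3.3 gives an $r$ with $a_j(r)\ge\varepsilon$ for all $j>n$. Lemma 3.2 then gives $w_r=w'_r$, a contradiction. ∎

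*Proof of Theorem 1(2),(3), assuming Theorem 2.* By Proposition 3.4, Lemma 2.2 and (F3), all maps near $f$ have SH and minimal $W^s$. Together with Theorem 2, this gives (2).

If $\beta>1$, the origin has $a=1-\beta<0$, so it is hyperbolic of index 1 and Theorem 2 applies in full. If $\beta<1$, Lemma 3.1 with $r=1$ shows that $f$ is Anosov. So for $\beta\le1$ the map is a limit of Anosov maps and has no robust heterodimensional cycle. ∎

## 4. Proof of Theorem 2

Let $f$ be as in Theorem 2. Put $L=\max\|Df\|$, and fix $\lambda<1$ such that $f^n$ contracts stable lengths by a factor $O(\lambda^n)$. Define
$$\phi_x(t)=H^c(x_t)-H^c(x).$$

Suppose first that $\phi\equiv0$. Then $H$ maps unstable leaves onto dense lines, so the closure of each unstable leaf contains $\mathcal R$. Hence $W^u$ is minimal by Lemma 2.1.

In this case there is no hyperbolic periodic point of index 1. Such a point would lie in a center arc $I$ that shrinks under iteration and so is contained in a fibre. The stable saturation of $\bigcup_rI_r$ would then have nonempty interior and miss $\mathcal R$.

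**From now on assume $\phi\not\equiv0$.**

### 4.1 Unstable leaves cross modulo stable holonomy

**Lemma 4.1.** *There are $R_1,\eta_1>0$ with the following property. For all $x,y\in\mathbb R^3$ there are $|\tau|,|t|\le R_1$ and $v\in\mathbb Z^3$ such that:*

- *$y'=y_\tau+v$ lies in $W^{cs}(x)$, and $|y'-x|\le R_1$;*
- *the numbers $H^c(y')-H^c(x)$ and $H^c(y'_t)-H^c(x_t)$ have opposite signs and absolute values greater than $\eta_1$.*

*Proof.* We first show that no $\phi_y$ is linear. If $\phi_y$ were linear, then
$$\phi_{f^ny}(t)=\lambda_c^n\phi_y(\lambda_u^{-n}t)\to0,$$
so $K_0=\{z:\phi_z\equiv0\}$ would be nonempty. This set is closed and invariant under the flow and $\mathbb Z^3$. Its image under $H$ contains a line parallel to $E^u_A$, so $H(K_0)=\mathbb R^3$.

Choose $w,t$ with $\phi_w(t)\neq0$, and $z\in K_0\cap W^c(w)$ with $H^c(z)=H^c(w)+\frac12\phi_w(t)$. Then the time-$t$ map of the flow reverses the order of $z$ and $w$, which is impossible.

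Now fix $x,y$. If $\phi_{y_\tau}=\phi_x$ for all $\tau$, then $\phi_y$ is additive and continuous, hence linear. So $\kappa=\phi_{y_\tau}(t)-\phi_x(t)\ne0$ for some $\tau,t$.

The projection of $\mathbb Z^3$ along $E^s_A$ is dense. We can therefore choose $v\in\mathbb Z^3$ and adjust $\tau$ slightly so that $H^u(y')=H^u(x)$ and $H^c(y')-H^c(x)$ is close to $-\kappa/2$. Then $H^c(y_t')-H^c(x_t)$ is close to $\kappa/2$.

The same $v$ and $t$ work for all nearby pairs. Compactness of $\mathbb T^3\times\mathbb T^3$ gives uniform constants. ∎

As $r$ goes from $0$ to $t$, the point $\Pi_{x_r}(y'_r)$ passes from one side of $x_r$ to the other. Its stable distance to $y'_r$ is uniformly bounded, by compactness.

### 4.2 Filling a disc with controlled distortion

The next argument is a variant of the topological drift of [ACW]. The new ingredient is a cost function $D$, which will record distortion along backward orbits.

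**Proposition 4.2.** *Let $D:\mathbb T^3\to[0,\infty]$ be finite at some point, and suppose that*
$$D(fz)\le1+J_1(z)^{-\theta}D(z),\qquad D(z_r)\le C\,D(z)\quad(|r|\le1).\tag{4.1}$$
*Then, for some $C_2$, the closure of $\{D\le C_2\}$ contains an open disc of a center-unstable leaf.*

*Proof.* Replace $D$ by its lower semicontinuous envelope, which still satisfies (4.1). By the second inequality in (4.1), it is enough to find a nontrivial center arc on which $D$ is bounded.

A *cluster* consists of a center arc $I$ and points $z_1,\dots,z_m$, with $z_i\in W^s(w_i)$ for some $w_i\in I$. We attach four quantities to it:

- its *size* is the length $|I|$;
- its *shape* is the vector in $[0,1]^m$ of positions of the $w_i$ in $I$, in normalized arclength;
- its *spread* is $\max_i d_s(z_i,w_i)$;
- its *cost* is $\max_iD(z_i)$.

Put $\Sigma_n=\sum_{j=0}^n|f^jI|^\theta$. The distortion of $f^n|I$ is at most $e^{C\Sigma_n}$. Iterating (4.1) gives
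$$J_n(z)^\theta D(f^nz)\le D(z)+\sum_{j=1}^nJ_j(z)^\theta.$$
Combining this with (2.1), we get
$$|f^nI|^\theta D(f^nz_i)\le e^{C(\Sigma_n+\mathrm{spread}^\theta)}\big(|I|^\theta D(z_i)+\Sigma_n\big).\tag{4.2}$$

Choose $\delta_0$ so that $\log J_1$ varies by less than $\chi/2$ on arcs of length $\delta_0$. If $I$ has an endpoint in $X_f$ and $|f^jI|<\delta_0$ for all $j<n$, then
$$|f^nI|\ge C^{-1}e^{\chi(n-j)/2}|f^jI|\qquad(0\le j\le n).\tag{4.3}$$

Call $a\in(0,1)^m$ *attainable* if there is a sequence of clusters such that:

- the sizes tend to $0$ and the shapes tend to $a$;
- the spreads and costs are bounded;
- for each arc $I$ of the sequence, some forward iterate of an endpoint of $I$ lies in $X_f$.

**Claim.** *There is $C_1$, independent of $m$ and $a$, with the following property. If $a$ is attainable and $0<\delta\le\delta_0$, then there is a cluster with spread $0$, cost at most $C_1$, size in $[\delta,L\delta]$ and shape $(\psi(a_i))_i$. Here $\psi$ is an increasing homeomorphism of $[0,1]$ with bi-Lipschitz constant at most $e^{C_1\delta^\theta}$.*

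We modify the given sequence of clusters in three steps. All limits are taken along this sequence.

*Step 1: make the spread negligible.* Fix $\nu\in(\lambda^\alpha,1)$, and let $n$ be the first time with $|f^nI|\ge\nu^n$. This time exists, because (4.3) prevents $|f^jI|$ from tending to $0$ as $j\to\infty$. Since $|I|\to0$, we have $n\to\infty$.

For $j\le n$ we have $|f^jI|\le\min(L^j|I|,L\nu^{j-1})$. Hence $\Sigma_n\to0$ by dominated convergence. Apply $f^n$ to the cluster. By (4.2) and the choice of $\nu$, the new clusters satisfy
$$\text{size}\to0,\qquad\text{shape}\to a,\qquad\text{size}^\theta\cdot\text{cost}\to0,\tag{4.4}$$
and also $\text{spread}^\alpha=o(\text{size})$.

*Step 2: move to $X_f$.* By SH, we can flow the cluster for a bounded time $r$ so that an endpoint of its arc lies in $X_f$. By (F2), $(z_i)_r$ is within $o(\text{size})$ of $(w_i)_r$. Since $E^s$ and $E^c$ are uniformly transverse, the same holds for the stable projection of $(z_i)_r$ to the center leaf.

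The flow is uniformly $C^1$ between center leaves, and it changes the cost by a bounded factor. So we obtain clusters that still satisfy (4.4) and have spread tending to $0$.

*Step 3: expand.* Iterate until the first time $n$ at which the size is at least $\delta$. By (4.3), this time exists and $\Sigma_n\le C\delta^\theta$. By (4.2) and (4.4), the resulting cost is at most
$$C\delta^{-\theta}\big(o(1)+C\delta^\theta\big).$$
Here $C$ does not depend on $m$ or $a$, because the spread is now at most $1$. Pass to a convergent subsequence modulo $\mathbb Z^3$ and use lower semicontinuity. This proves the Claim.

**Every $a\in(0,1)^m$ is attainable.** We use induction on $m$. The case $m=0$ is trivial.

Suppose $a$ is attainable, and let $a_{m+1}\in(0,1)$. Letting $\delta\to0$ in the Claim gives clusters $(I;z_1,\dots,z_m)$ with spread $0$, bounded cost, sizes tending to $0$ and shapes tending to $a$.

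Fix $y$ with $D(y)<\infty$. Apply Lemma 4.1 to $y$ and an endpoint $x$ of $I$. When $I$ is short, $H^c$ varies by less than $\eta_1$ on $I$ and on $I_t$. So $\Pi_{x_r}(y_r')$ passes from one side of the whole arc $I_r$ to the other. Its normalized position depends continuously on $r$, and is therefore within $|I|$ of $a_{m+1}$ on some open interval of parameters.

By SH, this interval contains an $r$ such that a forward iterate of $x_r$ lies in $X_f$. The clusters
$$(I_r;\ (z_1)_r,\dots,(z_m)_r,\ y'_r)$$
have bounded spread and cost. By (F2), their sizes tend to $0$ and their shapes tend to $(a,a_{m+1})$. This completes the induction.

Finally, apply the Claim with $a_i=i/(m+1)$ and $\delta=\delta_0$, and let $m\to\infty$. A limit of the resulting arcs is a center arc of length at least $\delta_0$ on which $D\le C_1$. ∎

### 4.3 Minimality of $W^u$

Let $K,K'\subset\mathbb T^3$ be minimal sets of the flow. By Lemma 4.1 and the remark after it, $f^{-n}K$ and $f^{-n}K'$ are joined by a stable arc of length bounded independently of $n$. Applying $f^n$ shows that $d(K,K')=0$. So there is a unique minimal set $K$, and $f(K)=K$.

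Apply Proposition 4.2 with $D=0$ on $K$ and $D=\infty$ elsewhere. It shows that $K$ contains a center-unstable disc. Since $W^s$ is minimal, every sufficiently long stable arc meets this disc. Applying this to a stable arc through $f^{-n}x$ gives $d(x,K)=O(\lambda^n)$ for every $x$. Hence $K=\mathbb T^3$.

### 4.4 Property SH for $f^{-1}$

Let $p$ be a hyperbolic periodic point of index 1. Property SH is unchanged by passing to an iterate, so in this subsection we may assume $f(p)=p$. Put $n(t)=\min\{n\ge0:|t|\le\lambda_u^n\}$ and define
$$D(p_t)=\sum_{j=0}^{n(t)}J_{-j}(p_t)^\theta,\qquad D=\infty\ \text{ off }W^u(p).$$
The first inequality in (4.1) holds because $n(\lambda_ut)\le n(t)+1$. The second follows from bounded distortion along unstable leaves, since $|n(t+r)-n(t)|$ is bounded for $|r|\le1$.

Let $\Delta$ be the disc given by Proposition 4.2. Choose $R$ so that every stable arc $\gamma$ of length $R$ has an interior point $x\in\Delta$. There are points $z=p_t$ arbitrarily close to $x$ with $D(z)\le C_2$. After sliding $z$ slightly along the flow, we may assume that $z\in W^{cs}_{loc}(x)$ and $D(z)\le C_3$, for a fixed $C_3$. Then $y=\Pi_z(x)$ lies in $\gamma$, and $y$ is joined to $z$ by an arbitrarily short center arc $I$.

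Fix $G$ with $G^\theta>C_3$. Since $f^{-n(t)}z\in\{p_r:|r|\le1\}$, we have, up to uniformly bounded factors,
$$J_{-j}(z)\asymp J_{-n(t)}(z)\,J_{-1}(p)^{\,j-n(t)}\qquad(j\ge n(t)).$$
Here $J_{-1}(p)>1$. So there is a first $N$ with $J_{-N}(z)\ge2G$. It satisfies $N>n(t)$ and
$$\sum_{j=0}^NJ_{-j}(z)^\theta\le C_3+CG^\theta .$$

This bound does not depend on $z$. We may therefore choose $z$ so that $|I|^\theta(C_3+CG^\theta)$ is as small as we like.

We claim that $f^{-j}|I$ then has distortion at most $2$ for every $j\le N$. Indeed, if this holds for all $i<j$, then $|f^{-i}I|\le2|I|J_{-i}(z)$ for those $i$. So $\sum_{i<j}|f^{-i}I|^\theta$ is small, and the claim holds for $j$.

In particular, $J_{-N}(y)\ge G$. Since $G$ is arbitrary, Lemma 2.2 shows that $f^{-1}$ has SH. Applying (F3) to $f$ and to $f^{-1}$ shows that both strong foliations are robustly minimal.

### 4.5 The robust cycle

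By Lemma 2.2, SH holds with uniform constants near $f$. Choose $N$ with $C^{-1}e^{\chi N}\ge2$. The set
$$Y=\{x:J_N(f^jx)\ge2\ \text{for all }j\in\mathbb Z\}$$
is compact, invariant and hyperbolic of index 2. Fix a small $\epsilon>0$. By compactness, if $g$ is close enough to $f$, then the forward $g$-orbit of each point of $X_g$ eventually stays within $\epsilon$ of $Y$.

Take a finite $\epsilon$-dense set $\{y_i\}\subset Y$. Draw an arrow $i\to j$ whenever $d(fy_i,y_j)\le(2L+3)\epsilon$. By shadowing, the irreducible components of this graph code finitely many transitive hyperbolic sets $\Lambda_l$ of index 2, each with dense periodic points.

A forward $g$-orbit that stays $\epsilon$-close to $Y$ follows a path in the graph. This path eventually remains in one component. So the orbit lies in the stable set of the continuation of some $\Lambda_l$.

Since $W^s$ is minimal, all periodic points of index 2 are homoclinically related. Adding finitely many transverse connecting orbits to $\bigcup_l\Lambda_l$ gives a chain transitive hyperbolic set. For this set the same graph construction is irreducible. It therefore yields a transitive hyperbolic set $\Lambda\supset\bigcup_l\Lambda_l$ of index 2.

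For $g$ near $f$, the leaf $W^u(p_g)$ meets $X_g\subset W^s(\Lambda_g)$. The strong stable leaf of $p_g$ is dense, so it meets the two-dimensional unstable manifolds of $\Lambda_g$. Thus $\Lambda$ and the orbit of $p$ form a robust heterodimensional cycle. This proves Theorem 2, and with it Theorem 1. ∎

## 5. Proof of Theorem 3

We first build a continuous map that has a trapping region and is monotone along the center lines of a linear map. We then smooth a high iterate of it.

The construction uses a substitution acting on stepped surfaces, in the spirit of [ABI]. Partially hyperbolic maps with proper attractors were constructed in other settings by Bonatti and Guelman [BG] and by Shi [Sh].

### 5.1 Coordinates and tilings

Let
$$M=\begin{pmatrix}2&1&0\\1&2&1\\0&1&1\end{pmatrix}\in SL(3,\mathbb Z).$$
Its eigenvalues are $\lambda_s\approx0.198$, $\lambda_c\approx1.555$ and $\lambda_u\approx3.247$. The eigenvector for $\lambda$ is $(1,\lambda-2,\frac{\lambda-2}{\lambda-1})$.

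Since $M$ is symmetric, these eigenvectors define linear forms $u,c,s$ that $M$ multiplies by $\lambda_u,\lambda_c,\lambda_s$. We choose signs so that their values $u_i,c_i,s_i$ on the standard basis are as follows, to three decimals.

| | $e_1$ | $e_2$ | $e_3$ |
|---|---|---|---|
| $u$ | $1$ | $1.247$ | $0.555$ |
| $c$ | $-1$ | $0.445$ | $0.802$ |
| $s$ | $1$ | $-1.802$ | $2.247$ |

Use $(u,c,s)$ as coordinates on $\mathbb R^3$. Let $\pi=(u,c)$, and call the $c$-direction vertical.

A word in the letters $1,2,3$ describes a lattice path with steps $e_i$. Since every $u_i$ is positive, the projection of such a path is a graph over the $u$-axis. The slopes $c_i/u_i$ increase with $i$. Hence

$$\text{replacing a subword }ij\text{ by }ji,\text{ where }i<j,\text{ raises the projected path.}\tag{5.1}$$

Let $S=\sum|s_i|\approx5.049$. For $t\in\mathbb R$, the *stepped surface* at level $t$ is the boundary of the union of the unit lattice cubes that meet $\{s<t\}$. Its faces and edges are exactly the unit lattice squares and edges on which $0\le s-t<S$.

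Along a line on which $\pi$ is constant and $s$ increases, the minima of $s$ on the successive cubes increase. So each such line crosses the stepped surface exactly once. The faces therefore project to a tiling $\mathcal T_t$ of the plane by parallelograms. A tile spanned by $e_i,e_j$ with $i<j$ has lower boundary $ij$ and upper boundary $ji$. For $z\in\mathbb Z^3$ we have $\mathcal T_{t+s(z)}=\mathcal T_t+\pi z$.

### 5.2 The substitution

Put
$$w_1=11,\quad w_2=123,\quad w_3=3,\qquad U(u)=\lambda_uu+\tfrac12u_2,\qquad V(t)=\lambda_st-3 .$$
The steps of the word $2w_i$ add up to $Me_i$.

For a lattice edge $E=[x,x+e_i]$, let $L_E$ be the path starting at $Mx$ with word $2w_i2$. Its first edge is $[Mx,Mx+e_2]$, and its last edge is $[M(x+e_i),M(x+e_i)+e_2]$.

Write $\pi L_E$ as the graph of a function $\ell_E$. The map $U$ sends the endpoints of the interval $u(E)$ to the $u$-coordinates of the midpoints of these two edges. Define
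$$g_E=\ell_E\circ U\quad\text{on }u(E).$$
These functions agree at common vertices. They have three further properties.

**(a) Monotonicity.** Let $g^-$ and $g^+$ be the functions given by the $g_E$ along the lower and upper boundaries of a tile. Then $g^-\le g^+$.

Indeed, they come from the paths $2w_i2w_j2$ and $2w_j2w_i2$, where $i<j$. The word $w_i2w_j$ is turned into $w_j2w_i$ by moves (5.1):
$$\begin{aligned}
(1,2):\quad&112123\to121123\to121213\to122113\to122131\to122311\to123211,\\
(1,3):\quad&1123\to1213\to2113\to2131\to2311\to3211,\\
(2,3):\quad&12323\to21323\to23123\to32123 .
\end{aligned}$$

**(b) Agreement near the ends.** The two paths share their first and last edges. So $g^-=g^+$ within horizontal distance $u_2/(2\lambda_u)$ of the leftmost and rightmost vertices of the tile.

**(c) Strict inclusion.** If $s-t\in[0.2,4.8]$ on $E$, then $s-V(t)\in[0.3,4.5]$ on $L_E$.

To see this, list the values of $s$ on the prefixes of the three words.

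| word | values of $s$ on prefixes |
|---|---|
| $2112$ | $0,\ -1.802,\ -0.802,\ 0.198,\ -1.604$ |
| $21232$ | $0,\ -1.802,\ -0.802,\ -2.604,\ -0.357,\ -2.159$ |
| $232$ | $0,\ -1.802,\ 0.445,\ -1.357$ |

They all lie in $[-2.7,0.5]$. At a vertex of $L_E$, the value of $s-V(t)$ is one of these numbers plus $3+\lambda_s(s(x)-t)$, and this last quantity lies in $[3,4]$.

### 5.3 A continuous map with a trapping region

Fix a small $\epsilon>0$. By (b), we may assume that $g^-=g^+$ wherever the vertical section $[c^-,c^+]$ of a tile has length at most $3\epsilon$. Let $\omega$ be continuous and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. On each tile of $\mathcal T_t$ define
$$G_t(u,c)=g^-(u)+\big(g^+(u)-g^-(u)\big)\,\omega\Big(\frac{c-c^-(u)}\epsilon\Big).$$

This function equals $g^-$ within $\epsilon$ of the bottom of each section, and $g^+$ within $\epsilon$ of the top. So $G_t$ is continuous on the plane. It equals $g_E(u)$ at all points within vertical distance $\epsilon$ of an edge $\pi E$ of $\mathcal T_t$. By (a), it is nondecreasing in $c$.

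On bounded sets, $G_t$ is piecewise constant in $t$. Therefore
$$F(u,c,t)=\Big(U(u),\ \ 5\!\int_{-0.1}^{0.1}G_{t+r}(u,c)\,dr,\ \ V(t)\Big)$$
is continuous, and its middle coordinate is nondecreasing in $c$. For $z\in\mathbb Z^3$, the identity $L_{E+z}=L_E+Mz$ gives $F(p+z)=F(p)+Mz$. So $F$ descends to $\mathbb T^3$.

Let $N$ be the set of points $(u,c,t)$ for which there is a lattice edge $E$ such that:

- $s-t\in[0.2,4.8]$ on $E$, and
- $(u,c)$ is within vertical distance $\epsilon$ of $\pi E$.

This set is nonempty, closed and $\mathbb Z^3$-invariant. There are three edges modulo $\mathbb Z^3$, so $N$ has volume $O(\epsilon)$ in $\mathbb T^3$. Thus $N\neq\mathbb T^3$ for small $\epsilon$.

Let $(u,c,t)\in N$, with corresponding edge $E$. Then $\pi E$ is an edge of $\mathcal T_{t+r}$ for all $|r|\le0.1$, so
$$F(u,c,t)=\big(U(u),\ \ell_E(U(u)),\ V(t)\big).$$
The number $U(u)$ lies in the interior of the domain of $\ell_E$. By (c), $N$ contains every point $(u',c',t')$ with $u'$ in that domain, $|c'-\ell_E(u')|\le\epsilon$ and $|t'-V(t)|\le0.1$. Hence
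$$F(N)\subset\operatorname{int}N .$$

### 5.4 Smoothing

Measure distances in the coordinates $(u,c,s)$. Choose a compact set $N_1\subset\mathbb T^3$ and $\delta\in(0,1)$ such that $N_1$ contains the closed $\delta$-neighbourhood of $F(N)$, and $N$ contains the closed $\delta$-neighbourhood of $N_1$.

Write $F^n=(U^n,\Gamma_n,V^n)$. Then $\Gamma_n$ is nondecreasing in $c$, and $\Gamma_n-\lambda_c^nc$ is periodic. Summing a geometric series gives
$$|\Gamma_n-\lambda_c^nc|\le C\lambda_c^n,$$
with $C\ge1$ independent of $n$. We modify $\Gamma_n$ three times.

1. **Average vertically.** Replace $\Gamma_n$ by its average over $[c-\delta,c+\delta]$. The $c$-derivative of the result lies in $[0,(1+C/\delta)\lambda_c^n]$. By the intermediate value theorem, the new image of any point is the $F^n$-image of a point at most $\delta$ away. So the new map sends $N_1$ into $F^n(N)\subset F(N)$.

2. **Smooth.** Convolve with an even smooth probability density of very small support. This changes the function by less than $\delta/3$. It preserves the derivative bounds and the bound $C\lambda_c^n$ on the difference from $\lambda_c^nc$. Call the result $\widehat\Gamma$.

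3. **Make it strictly monotone.** Put $\Psi=(1-\vartheta)\widehat\Gamma+\vartheta\lambda_c^nc$, where $\vartheta=\delta/(3C\lambda_c^n)$. Then $|\Psi-\widehat\Gamma|\le\delta/3$.

The map $f=(U^n,\Psi,V^n)$ is $C^\infty$. It satisfies $f(p+z)=f(p)+M^nz$ for $z\in\mathbb Z^3$, and $f(N_1)\subset\operatorname{int}N_1$. For large $n$,
$$\lambda_s^n<\frac\delta{3C}\le\partial_c\Psi\le\Big(1+\frac C\delta\Big)\lambda_c^n<\lambda_u^n .\tag{5.2}$$

So $f$ permutes the vertical lines and maps each one diffeomorphically onto its image line. It is therefore a diffeomorphism of $\mathbb R^3$, and it induces a diffeomorphism of $\mathbb T^3$ homotopic to $M^n$. Its derivative is
$$Df=\begin{pmatrix}\lambda_u^n&0&0\\ *&\partial_c\Psi&*\\0&0&\lambda_s^n\end{pmatrix}.$$

The vertical direction $E^c$ is invariant. By (5.2), the graph transform of $Df$ on line fields $\partial_u+h\,\partial_c$ is a uniform contraction. So is the graph transform of $Df^{-1}$ on line fields $\partial_s+h\,\partial_c$. Their fixed points are continuous invariant bundles $E^u$ and $E^s$, with rates $\lambda_u^n$ and $\lambda_s^n$. By (5.2) again, the splitting $E^s\oplus E^c\oplus E^u$ is partially hyperbolic.

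Finally, the condition $f(N_1)\subset\operatorname{int}N_1$ is open in $f$, and it prevents sufficiently fine pseudo-orbits from leaving $N_1$. This proves Theorem 3. ∎
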